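# Robust time-periodic orbits in finite-range interacting particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a translation-invariant, finite-range, continuous-time interacting particle system on ℤ^d, for d large, whose law can oscillate periodically forever. The local state space is finite and all rates are strictly positive. The periodic orbit consists of translation-invariant measures, and it persists under every small change of the rates. Previous examples had infinite range or a continuous local state space. The proof adapts a method of de Maere and Ponselet: follow a single path of influence, and attach a Toom graph wherever the path leaves the pure phase.

## 1. Introduction

An *interacting particle system* is a continuous-time Markov process on Σ^{ℤ^d}, with Σ finite, in which the site v jumps to the state σ ≠ η_v at rate λ(θ_vη, σ). Here θ_v is the shift. The system has *range r* if λ(η,σ) depends only on σ and on η in [−r,r]^d. For fixed d, Σ and r, the rate functions form a finite-dimensional cone.

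Let S_t be the semigroup. A probability measure μ lies on a *periodic orbit* if μS_P = μ for some P > 0 but μ is not stationary. Can a finite-range system have a periodic orbit?

In discrete time this is easy: compose Toom's rule with a spin flip. In continuous time there is no external clock. The independent Poisson clocks must be prevented from making the phase diffuse.

**Previous results.**

- For d = 1 the answer is no. Mountford [11] and Ramírez and Varadhan [12] proved that all limit points of a finite-range system are stationary.
- Jahnel and Köppl [6] excluded periodic orbits for reversible short-range systems in d ≤ 2.
- Maes and Shlosman [10] exhibited rotating states for circle-valued spins, and conjectured them for a finite-state clock model.
- Jahnel and Külske [8] constructed the first non-degenerate finite-state example, in d ≥ 3. Jahnel and Köppl [7] gave long-range examples in d = 1, 2. The rates in both papers have infinite range. They are derived from Gibbs measures of XY-type models so as to reproduce a rotation exactly.
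- Heuristics and simulations predict finite-range examples for d ≥ 3 [1, 5].

To my knowledge, no finite-range, finite-state example was known in any dimension.

**Theorem.** For every d ≥ 200 000 there are a finite set Σ, a range r, numbers P, c₀ > 0, a function O: Σ → {0,1}, and a nonempty **open** set of **strictly positive** rate functions of range r with the following property. Each of these systems has a translation-invariant probability measure μ such that

$$\mu S_P=\mu,\qquad \int O(\eta_0)\,d\mu-\int O(\eta_0)\,d(\mu S_{P/2})\ \ge\ c_0 .$$

So continuous time-translation symmetry can be broken by finite-range dynamics without fine tuning, and the theorem of [11, 12] fails in high dimension.

The dimension and the alphabet are very large and have not been optimised. The theorem does not cover d = 3 or the specific models of [1, 10]. We claim neither that the orbit is attracting nor that the stationary measure is unique.

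**Outline.** The configuration stores a hierarchical network of wires and gates. As in Gács and Reif [4], Toom's rule in additional dimensions protects the network from noise. A node of level k carries a square wave with period proportional to 2^k. It reads many nodes of level k+1, averages out their timing errors, and doubles their frequency. We drive level K from outside and show that level 0 stays in phase, uniformly in K. The density of driven sites tends to 0 as K → ∞, which leaves a periodic orbit of the undriven system.

Averaging requires the inputs of a node to be almost independent, although the noise lets any two sites communicate. Here we use the idea of de Maere and Ponselet [3]: attach Toom graphs to the bad points of a path of influence, and discard those that overlap (Section 5).

Averaging also requires control of a wire while it switches. For this we use nested thresholds (Section 6), an idea related to quorum arguments in fault-tolerant computing [13]. The random phases in Section 7 play the role of dither in signal processing.

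## 2. The particle system

Throughout, |·| is the sup norm on vectors and cardinality on sets. Put

$$m=1000,\quad n=2m+1,\quad M=2nm+1,\quad H=2\cdot4^m,$$
$$C_*=2H(2M)^n,\quad \beta=\frac1{200C_*},\quad B=2^{49000},\quad D=d-n-2.$$

Since 2M < 2^{23}, we have C_* < 2^{48025}. Hence

$$4\cdot12500^2/B\le\beta/2,\qquad B^2<2^{D/2-1}.\tag{1}$$

Large integers L and N and a small ε > 0 will be chosen later, in this order. Constants called C, C₀, C′, … depend only on d and the numbers above. They never depend on L, N, ε, or the cutoff K introduced below.

Write a site as (x,y,u,z) ∈ ℤ × ℤ^D × ℤ × ℤ^n. Call c = (x,y) its *column* and x its *layer*. Let **e**₁,…,**e**ₙ be the unit vectors of ℤ^n.

**States.** A state consists of a *label* and m *counters*. For a = 1,…,m, counter a takes values in {0,…,2N4^a}. We say that *lane a is on* if this counter is positive. Let Y ∈ [0,1] be the fraction of lanes that are on.

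A *pointer* is a vector Δ ∈ ℤ^D with |Δ| ≤ 600. From the column (x,y) it points to (x+1, y+Δ). A label is one of the following:

- *blank*;
- a *wire label*, consisting of one pointer;
- a *gate label*, consisting of B pointers, a map γ: {1,…,B} → {0,1,2,3,∗}, and a flag in {0,1}.

**The update Φ.** At the site (c,u,z), first adopt the label held by a strict majority of the n sites (c, u+1, z+M**e**_ι), ι = 1,…,n. If there is no such label, become blank. The new label then determines which lanes are *triggered*.

- *Blank.* No lane is triggered.
- *Wire label pointing to c′.* Count the indices ι such that lane a is on at some site (c′, u+1, z+M**e**_ι+b) with |b| ≤ a. Lane a is triggered if this count is at least ϑ_a = 2(m−a)+2. Note that 2 ≤ ϑ_a ≤ n−1.
- *Gate label pointing to c₁,…,c_B.* For each ι, let Y_i be the value of Y at (c_i, u+1, z+M**e**_ι), and compute

$$G_g=\mathbf 1\Big\{\sum_{i:\gamma(i)=g}(Y_i-\tfrac12)>0\Big\}\quad(g=0,1,2,3),\qquad (G_0\wedge\neg G_1)\vee(G_2\wedge\neg G_3).\tag{2}$$

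All lanes of a gate are triggered if the last expression equals 1 for a majority of the ι. Otherwise none is.

Finally, the counter of each triggered lane is set to its maximum. Every other positive counter decreases by one.

**Rates.** Let r = M+m. We consider all rate functions

$$\lambda(\eta,\sigma)=\tfrac{3N}2\,\mathbf 1\{\Phi(\eta)=\sigma\}+\lambda_1(\eta,\sigma),\qquad 0\le\lambda_1\le\varepsilon,\tag{3}$$

where λ₁ is an arbitrary rate function of range r. Those with 0 < λ₁ < ε form the open set in the theorem.

We use the graphical construction [9]. Each site has *ordinary rings* at rate 3N/2, at which Φ is applied. It also has *noise rings* at rate ε|Σ|, carrying independent random variables that implement λ₁. These data, for all real times, are the *marks*.

Almost surely no two rings are simultaneous. Almost surely there is also no *infinite backward chain*: an infinite sequence of rings with decreasing times in a bounded interval and consecutive sites within distance r.

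## 3. The network

Let L_k = 2^kL. Fix distinct nonzero vectors ξ₁,…,ξ_B ∈ {0,1}^D.

A *node of level k ≥ 0* is a pair ν = (w,α), with w ∈ {1,…,B}^k and α = (α₀,α′) ∈ ℤ × ℤ^D. It occupies the column

$$x(\nu)=L_k(\alpha_0+3),\qquad y(\nu)=100L_k\alpha'+1000\sum_{i=1}^kL_{i-1}\xi_{w_i}+U_\nu .$$

The U_ν are independent, and U_ν is uniform on {0,…,L_k−1}^D. Nodes of level 0 are *roots*. They have density ρ = L^{−1}(100L)^{−D} among the columns.

The *sources* of ν are the B nodes ν_i = (wi, ⌊α/2⌋) of level k+1. Writing π = α mod 2, we have

$$x(\nu_i)-x(\nu)=(3-\pi_0)L_k,\qquad y(\nu_i)-y(\nu)=1000L_k\xi_i-100L_k\pi'+U_{\nu_i}-U_\nu .$$

Join ν to ν_i by a straight segment, and round y down in each integer layer. The resulting columns, endpoints included, form a *wire of level k* with *target* ν and *source* ν_i. Its slope has norm at most 501, so each column can point to the next. *Upstream* means reachable by moving repeatedly from target to source.

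The slopes of two distinct wires with the same target, or with the same source, differ by at least 10:

- For a common target, look at a coordinate where the two vectors ξ differ.
- For a common source and equal π₀, look at a coordinate where the two vectors π′ differ.
- For a common source and different π₀, look at a coordinate where ξ_i equals 1. One slope is at least 449 there, and the other is at most 334.

Rounding changes the distance between the two wires by less than 1. Therefore:

**(D)** At h ≥ 1 layers from their common endpoint, two such wires are at distance at least 9h. This distance strictly decreases on moving one layer towards that endpoint.

Two wires with no common endpoint *clash* if they come within distance 10√L_k in some layer, where k is the larger of their levels. A root is *good* if no wire upstream of it clashes with a wire of equal or higher level.

**Lemma 1.** For L large, each root is good with probability at least 1/2.

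*Proof.* Let e and e′ be wires of levels k′ ≤ k with no common endpoint, and condition on the endpoints of e. In a given layer, the D coordinates of e′ are independent. Each has the form ⌊const + tU + (1−t)U′⌋ with 0 ≤ t ≤ 1, where U and U′ are independent and uniform on at least L_k consecutive integers. So e and e′ clash with probability at most 4L_k(50/√L_k)^D.

A level-k wire with target (w,α) stays within CL_k of (L_kα₀, 100L_kα′). Hence at most CB^{k+1} wires of level k can clash with e. A root has B^{k′+1} upstream wires of level k′. Summing over k′ ≤ k, the probability that it is not good is at most

$$CL^{1-D/2}\sum_{k\ge0}\big(B^22^{1-D/2}\big)^k .$$

By (1), this tends to 0 as L → ∞. ∎

Fix such an L, with L > H+M. By the reverse Fatou lemma, we may fix the U_ν so that the good roots have upper density at least ρ/2 along centred cubes.

Keep the good roots and everything upstream of them, and delete all other nodes and wires. The network is now deterministic, and no two of its wires clash. By (D), distinct wires meet only at common endpoints.

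**Tubes.** Fix a cutoff K ≥ 1. A column is *used* if it lies on a wire of level less than K.

Let e be a wire of level less than K, with target ν. Let 𝒯_e be the infinite tree formed by e and everything upstream of it, with the column of ν removed. Its nodes of any given level lie in a single layer. Let x_K be the layer of its level-K nodes. For a column c = (x,y) with x > x(ν), put

$$h(c)=x-x(\nu),\qquad f(c)=\min\{|y-y'|:(x,y')\in\mathcal T_e\}+(x-x_K)_+ .$$

The function f is 602-Lipschitz. Define the *tube*

$$\mathcal R_e=\{c:\ h(c)\ge1,\ f(c)\le\sqrt{h(c)}\}.$$

On the tube, h is bounded in terms of K and L.

**Lemma 2.**

(a) Distinct wires with the same target have disjoint tubes.

(b) Let c ∈ ℛ_e be used, with f(c) > 0. Then c is an interior column of a wire, and the next column c⁺ of that wire towards its source satisfies f(c⁺) ≤ f(c)−1.

*Proof.* In a layer with h ≥ 1, the columns of 𝒯_e lie on wires of a single level k′ whose targets are in a strictly lower layer. Moreover h ≤ 6L_{k′}, so 2√h < 10√L_{k′}.

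(a) If k′ is the level of the two given wires, then by (D) the two trees are at distance at least 9h > 2√h in this layer. If k′ is larger, wires of level k′ in different trees have no common endpoint, because their words differ. They do not clash, so their distance again exceeds 2√h.

(b) Let c′ be a nearest column of 𝒯_e in the layer of c, lying on a wire e′ as above. Let c lie on a wire e″ of level less than K. Since f(c) > 0, the wire e″ does not belong to 𝒯_e. Since e′ and e″ do not clash, they have a common endpoint. Three cases are impossible.

- If the target of e″ is the source of e′, then e″ belongs to 𝒯_e.
- If the source of e″ is the target of e′, then e″ has no column in this layer.
- If the targets coincide, then either e″ belongs to 𝒯_e, or e′ = e and |c−c′| ≥ 9h > √h.

So the sources coincide. By (D), c is at most √h/9 < 2L_{k′} layers below the common source. Thus c is an interior column of e″. Both c and c⁺ have x ≤ x_K, and (D) gives the decrease of f. ∎

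## 4. Programmed systems and damage

A *programme* assigns a map γ to every node of level less than K, and a *drive* ℤ → {0,1} to every node of level K. It determines a *planned label* for each column:

- An interior column of a wire of level less than K has the wire label pointing to the next column towards the source.
- A node of level less than K has the gate label with the given γ, whose i-th pointer points along the wire to its i-th source. The flag is 1 exactly at roots.
- All other columns are blank.

Write I_j = [j, j+1). The *programmed system* starts at an integer time, with planned labels and zero counters. It evolves by the graphical construction, with one exception. At an ordinary ring during I_j in the column of a level-K node, all lanes are triggered if the drive equals 1 at j, and none is otherwise. We call these columns *driven*.

A *point* is a pair p = (v,j) of a site and an integer. It is *faulty* if, for some i ∈ [j−H, j], the site v has a noise ring in I_i, or its number of ordinary rings in I_i lies outside [N, 2N]. Let F be the set of faulty points.

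We will also compare two systems whose marks coincide at some sites and are independent at the others. In that case F denotes the union of their fault sets.

In both situations, let q bound the probability that a given point lies in F. We can make q arbitrarily small by taking N large and then ε small. Distinct points whose time indices agree modulo H+1 are faulty independently. So for every finite set A of points,

$$\mathbb P(A\subset F)\le q^{|A|/(H+1)}.\tag{4}$$

For p = (x,y,u,z,j) and ι = 1,…,n, let Box_ι(p) be the set of points (x′,y′,u+1,z′,j′) with

$$|x'-x|\le1,\quad|y'-y|\le600,\quad|z'-z-M\mathbf e_\iota|\le m,\quad|j'-j|\le H .$$

The set of *damaged* points is the smallest set that contains F and contains p whenever it meets two of the boxes of p. In particular:

> An undamaged point is not faulty, and at most one of its n boxes contains a damaged point.

We use the following published result.

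**Toom's graph lemma** ([15, Section II]; see properties (P1) and (P2) in [3, Section 5], and also [14]). Consider a monotone, non-constant cellular automaton with states 0 and 1. Call a subset of its neighbourhood a *zero-set* if zeros on that subset force the output 0. Suppose that the convex hulls of the zero-sets have empty intersection. Then there is a constant C with the following property. In any space-time configuration that is initially all 0, every point in state 1 is a vertex of a finite connected graph whose edges have length at most C, and in which at least a fraction 1/C of the vertices are *errors*. An error is a point in state 1 where the rule prescribes 0.

Apply this to the rule "at least two boxes contain a 1", with −u as time. The union of all the boxes of the origin except Box_ι is a zero-set. Its convex hull lies in

$$\{z_\iota\le m\}\cap\{z_1+\dots+z_n\ge M-nm\}.$$

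These n sets have empty intersection, because M > 2nm. Every damaged point is already damaged by a finite subset of F, and the errors of the resulting configuration lie in F.

Fix C₀ at least as large as r, H+1 and the edge length above. Call a finite set of points *linked* if it is connected by steps of length at most C₀. We have shown:

**(T)** Every damaged point belongs to a linked set Γ with |Γ| ≤ C|Γ∩F|.

From now on δ denotes a positive quantity that tends to 0 with q. It may change from line to line, but it does not depend on L, K, the programme, or the point considered.

**Lemma 3.** Fix a constant C. For every point p and every real t ≥ 1,

$$\mathbb P\big(\text{some linked }A\ni p\text{ has }\max(|A|,t)\le C|A\cap F|\big)\le\delta^{\,t}.$$

In particular, p is damaged with probability at most δ.

*Proof.* Given i = |A∩F|, there are at most (C′)^i choices of a linked set A ∋ p of size at most Ci together with a subset of size i. Apply (4) and sum over i ≥ t/C. The last claim follows from (T). ∎

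**Lemma 4.** Let (v,j) be undamaged, in a programmed system started by time j−H.

(a) Every ring at v in [j−H, j+1) is ordinary and sets the planned label.

(b) If lane a is on at some time in I_j, then it was triggered during I_{j−i} for some 0 ≤ i ≤ 2·4^a.

(c) If lane a was triggered during I_{j−i} for some 1 ≤ i < 4^a, then it is on throughout I_j.

(d) The state of v at a time t ∈ I_j is determined by its planned label and by its rings and triggers in [j−H, t].

*Proof.* We first show that a site v′ has its planned label at any time t′ after the start for which (v′,⌊t′⌋) is undamaged.

Suppose not. The last ring at v′ up to time t′ occurred after the start and no earlier than ⌊t′⌋−1, and it was ordinary. At that ring, at least two of the n sites consulted had a wrong label. One of them lies in a box without damage, so the argument can be repeated there. This produces an infinite backward chain, which is impossible.

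Now (a) follows, because at each ring in question at least n−1 of the consulted sites have the planned label.

For (b) and (d), note that 2·4^a unit intervals contain at least 2N4^a rings. Without a trigger, these empty counter a. For (c), the trigger is followed by fewer than 2N(i+1) ≤ 2N4^a rings before time j+1. ∎

## 5. Paths of influence

The next lemma is our version of the construction in [3, Section 5].

**Lemma 5.** Let p₀,…,p_J be points with |p_{i+1}−p_i| ≤ C₀. Let χ be a 602-Lipschitz function on these points. Suppose that χ(p_{i+1}) ≥ χ(p_i)+1 whenever i < J and p_i is undamaged. Then there is a linked set A containing p₀ and p_J such that

$$|A|\le1+\chi(p_J)-\chi(p_0)+C|A\cap F| .$$

*Proof.* To each damaged p_i with i < J, attach a set Γ_i given by (T). Examine these sets in order of decreasing size, and keep a set if it is disjoint from all those already kept.

Assign each damaged index i to a kept set Γ that meets Γ_i and has |Γ| ≥ |Γ_i|. Then p_i is within distance C|Γ| of every point of Γ.

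Now traverse the path from index 0 to index J. From an undamaged index, take one step. From a damaged index assigned to Γ, jump to the successor of the last index assigned to Γ. Each kept set is used at most once, and its jump has length at most C|Γ|.

Let J′ be the number of single steps, and let V be the total size of the sets used. Summing the increments of χ gives

$$J'\le\chi(p_J)-\chi(p_0)+CV.$$

Let A consist of the visited points, the sets used, and lattice paths joining both ends of each jump to its set. Then A is linked and |A| ≤ 1+J′+CV. The sets used are disjoint, so (T) gives V ≤ C|A∩F|. ∎

The *outlet* of a wire is its interior column next to the target.

**Proposition 6.** There is an integer T = T(K,L) with the following property. Let e be a wire of level less than K, and let j ∈ ℤ. Consider two programmed systems such that

- their programmes agree at all nodes of 𝒯_e;
- their marks coincide in the columns of ℛ_e and are independent elsewhere;
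- each starts by time j−T, not necessarily at the same time.

Then, at any given site in the outlet of e, their states at time j differ with probability at most δ.

*Proof.* By Lemma 2(b), the planned labels and the drives agree throughout ℛ_e. Define damage from the union of the two fault sets. An undamaged point is then undamaged in each system.

*Tracing a disagreement.* Suppose that the systems differ at a site v at time t, that the column of v lies in ℛ_e, and that both systems started by time ⌊t⌋−H. We find an earlier disagreement.

First let (v,⌊t⌋) be undamaged. By Lemma 4(a,d), some trigger at v differed during [⌊t⌋−H, t]. So the column is neither driven nor planned to be blank. At the time of that ring, the systems differed at a site read through a planned pointer. Move to that site and time. This increases x by exactly one.

Now let (v,⌊t⌋) be damaged. If the systems already differ at v at time t−1, move there. Otherwise, consider the first ring in (t−1, t] that makes them differ at v. At that time they differ at another site within distance r. Move to that site and time.

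Start from the given disagreement at the outlet. Stop on leaving ℛ_e, or when the condition on the starting times fails. The procedure terminates, since there is no infinite backward chain. Rounding times down gives points p₀,…,p_J with steps of length at most C₀.

*The path stays in a cone.* Let C be the constant of Lemma 5. By Lemma 3, outside an event of probability δ, every linked set A ∋ p₀ satisfies C|A∩F| ≤ |A|/2. Assume this.

Apply Lemma 5 with χ = x to the initial segment ending at p_i. As h(p₀) = 1, we obtain 1 ≤ |A| ≤ 2h(p_i). Hence

$$h(p_i)\ge1,\qquad|p_i-p_0|\le2C_0\,h(p_i)\qquad\text{for all }i.\tag{5}$$

Since h is bounded on ℛ_e, the path cannot approach the starting times if T is large. It therefore ends outside ℛ_e, with f(p_J) > √h(p_J) ≥ 1.

*Leaving the tube is unlikely.* Let p_i be the last point with f = 0. It is damaged, because the planned pointers of a column with f = 0 lead to columns with f = 0. Every later undamaged point before p_J lies in a used column. By Lemma 2(b), the step from such a point decreases f by at least one.

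Apply Lemma 5 to p_i,…,p_J with χ = −f. It gives a linked set A ∋ p_J with

$$|A|+f(p_J)-1\le C|A\cap F| .$$

Thus max(|A|, √h(p_J)) ≤ C|A∩F|. By (5) and Lemma 3, the probability that such a point p_J exists is at most

$$\sum_{h\ge1}(Ch)^{d+1}\delta^{\sqrt h}.$$

This tends to 0 with q. ∎

## 6. Two deterministic properties of wires

Consider a wire of level k < K. Let c₀ be the column of its source. Let c₁,…,c_ℓ be its interior columns in order, so that c_ℓ is the outlet. Then 2L_k−1 ≤ ℓ < 3L_k.

We say that a point (v,j) *has value 1* if all lanes of v are on throughout I_j. It *has value 0* if they are all off throughout I_j.

**Lemma 7.** Let p = (c_ℓ,u,z,j) be undamaged, in a programmed system started by time j−(ℓ+1)H.

(a) Let κ ∈ {0,1}. Suppose that every undamaged point (c₀, u+ℓ, z′, j′) with |z′−z| ≤ ℓ(M+m) and j−ℓH ≤ j′ ≤ j has value κ. Then p has value κ.

(b) Let p′ = (c_ℓ,u,z′,j′) be undamaged, with |z′−z| ≤ ℓ and ℓ+1 ≤ j′−j ≤ 2ℓ+1. Then, whatever the source does, for all t ∈ I_j and t′ ∈ I_{j′},

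$$Y_t(c_\ell,u,z)\le Y_{t'}(c_\ell,u,z')+1/m .$$

*Proof.* (a) Induct along the wire. At each relevant ring of an undamaged point, at least n−1 boxes show only the value κ. Since 2 ≤ ϑ_a ≤ n−1, every lane is triggered if κ = 1, and none is if κ = 0. Apply Lemma 4.

(b) We prove the following by induction on l = 0,…,ℓ.

> Let a < m. Let p = (c_l,u,z,j) and p′ = (c_l,u,z′,j′) be undamaged, with |z′−z| ≤ l and l+1 ≤ j′−j ≤ 2l+1, in a system started by time j−(l+1)H. If lane a is on at some time at p, then lane a+1 is on throughout at p′.

Summing over a at l = ℓ then gives (b).

By Lemma 4(b), lane a was triggered at the site of p during I_{j−i}, for some 0 ≤ i ≤ 2·4^a. Note that i+2 < 4^{a+1}.

For l = 0, the two sites coincide and j′ = j+1. At a node, all lanes are triggered together. So lane a+1 was triggered during I_{j′−(i+1)}, and Lemma 4(c) applies.

For the step from l to l+1, write

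$$z'-z=\zeta+\zeta',\quad|\zeta|\le l,\quad|\zeta'|\le1;\qquad j'-j=\tau+\tau',\quad l+1\le\tau\le2l+1,\quad\tau'\in\{1,2\}.$$

The trigger supplies ϑ_a indices ι for which lane a is on at some time at a point

$$p_\iota=(c_l,\ u+1,\ z+M\mathbf e_\iota+b_\iota,\ j-i),\qquad|b_\iota|\le a .$$

Shift this point by ζ in z and by τ in time. The result is

$$p'_\iota=(c_l,\ u+1,\ z'+M\mathbf e_\iota+(b_\iota-\zeta'),\ j'-(i+\tau')).$$

We have p_ι ∈ Box_ι(p) and p′_ι ∈ Box_ι(p′). So both points are undamaged for all but at most two of these indices.

By induction, lane a+1 is on throughout at p′_ι for at least ϑ_a−2 = ϑ_{a+1} indices. Since |b_ι−ζ′| ≤ a+1, every ring at the site of p′ during I_{j′−(i+τ′)} triggers lane a+1. There is such a ring, and 1 ≤ i+τ′ < 4^{a+1}. Lemma 4(c) completes the step. ∎

## 7. Passing the phase down the network

Put

$$s_k=100HL_k,\qquad P_k=1000s_k .$$

Let sq_k(j) equal 1 if j mod P_k lies in [0, P_k/2), and 0 otherwise. Call j *k-safe* if its distance from (P_k/2)ℤ is at least s_k.

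Give each node ν of level at most K a *phase* φ_ν ∈ ℤ/P_Kℤ. Below we will choose a deterministic integer *offset* o_e for each wire e of level less than K.

A node of level K is *tuned* if its drive is j ↦ sq_K(j−φ_ν).

Let ν have level k < K, with wires e_i to its sources ν_i. It is *tuned* if, for g ∈ {0,1,2,3},

$$\gamma(i)=g\iff\varphi_{\nu_i}+o_{e_i}-\varphi_\nu-gP_{k+1}/4\in[-20s_k,20s_k)\pmod{P_{k+1}},\tag{6}$$

and γ(i) = ∗ when there is no such g.

A *cell* of a level-k node with column c is a set of points

$$\{(c,u,z,j):\ |z-z_0|\le L_k,\ \ j_0\le j\le j_0+L_k\},$$

where u, z₀ and j₀ are fixed. The cell is *correct* if all its undamaged points have value sq_k(j₀−φ_ν).

**Proposition 8.** Suppose that q is small enough, independently of K. Then there are offsets o_e and integers T₀,…,T_K with the following property.

Let ν have level k ≤ K, and fix φ_ν. Let the phases of the nodes upstream of ν be independent, uniform, and independent of the marks. Take any programme, depending on these phases, in which ν and its upstream nodes of level at most K are tuned.

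If j₀−φ_ν is k-safe and the system starts by time j₀−T_k, then each cell of ν with initial time j₀ is correct with probability at least 1−β.

*Proof.* We use downward induction on k. For k = K, the drive is constant on [j₀−H, j₀+L_K]. So Lemma 4 gives the claim with T_K = H.

Let k < K. Write s = s_k and Q = P_{k+1} = 2000s. Put T_* = T + T_{k+1} + (3L_k+1)H and T_k = T_* + s.

**Step 1: the mean response of a wire.** Let e be a wire of level k, with source ν′. Define its *reference programme* as follows. The nodes of 𝒯_e of level at most K are tuned, with independent uniform phases. All other nodes have γ ≡ ∗ or zero drive. Only offsets of higher levels are involved, and these are already defined.

Run the reference system from time j−T_*. Let Ỹ_j be the value of Y at time j at a given site of the outlet. Define the Q-periodic function

$$\psi_e(\tau)=\mathbb E\big[\tilde Y_j\ \big|\ j-\varphi_{\nu'}\equiv\tau\bmod Q\big].$$

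It does not depend on the site, by translation invariance in (u,z). It does not depend on j either. Indeed, adding the same integer to all phases preserves their law and the maps (6), and translates the drives in time.

Suppose that τ is at distance at least 3s from (Q/2)ℤ. Since ℓH ≤ s and s_{k+1} = 2s, all integers in [τ−ℓH, τ] are (k+1)-safe and lie in the same half-period.

The source points in Lemma 7(a) are covered by at most C_* cells with initial times in [j−ℓH, j]. It suffices to use 2M cells in each z-direction and 2H in time. By the induction hypothesis and Lemmas 3 and 7(a),

$$|\psi_e(\tau)-\mathrm{sq}_{k+1}(\tau)|\le C_*\beta+\delta\le\tfrac1{100}.\tag{7}$$

We assume nothing about the other values of ψ_e, except that they lie in [0,1].

**Step 2: choice of the offset.** Let Ψ_e(τ) be the average of ψ_e over the 40s integers in (τ−20s, τ+20s]. By (7), for |τ| ≤ 16s,

$$\Psi_e(\tau+1)-\Psi_e(\tau)=\frac{\psi_e(\tau+1+20s)-\psi_e(\tau+1-20s)}{40s}\ge\frac1{50s}.$$

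Also, Ψ_e(−4s) ≤ (19+0.21)/40 < 1/2 and Ψ_e(4s) ≥ 0.99·21/40 > 1/2. Choose an integer o_e ∈ [−4s, 4s) such that Ψ_e(o_e) ≤ 1/2 ≤ Ψ_e(o_e+1). Then

$$\Psi_e(o_e+\tau)\ge\tfrac12+\tfrac1{200},\qquad\Psi_e(o_e-\tau)\le\tfrac12-\tfrac1{200}\qquad\text{for }s/2\le\tau\le970s.\tag{8}$$

For τ ≤ 12s, this follows from the bound on the increments. For τ ≥ 12s, at least 25s of the 40s averaged values lie in the appropriate plateau of (7).

**Step 3: two samples control each input.** Consider the given cell of ν. Let e_i, for i = 1,…,B, be the wires with target ν. Let e_i have ℓ_i interior columns and outlet c_i.

The gate inputs that determine the cell are read at points (c_i, u+1, z, j) with

$$|z-z_0|\le L_k+M\le\ell_i,\qquad j_0-H\le j\le j_0+L_k\le j_0-H+\ell_i .$$

Set j_i⁻ = j₀−H−ℓ_i−1 and j_i⁺ = j₀−H+2ℓ_i+1. Both are within s/2 of j₀. Let Y_i^± be the value of Y at the site (c_i, u+1, z₀) at time j_i^±.

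Outside an event of probability 2Bδ, these 2B sample points are undamaged. By Lemma 7(b), every input Y_i read at an undamaged point then satisfies

$$Y_i^--1/m\le Y_i\le Y_i^++1/m.\tag{9}$$

**Step 4: independence.** For each i, run the reference system of e_i from time j_i^± − T_*. Use the true phases in 𝒯_{e_i} and the true marks in ℛ_{e_i}. Elsewhere use fresh marks, chosen independently for each i. Let Ỹ_i^± be the corresponding sample.

Apply Proposition 6 conditionally on the phases. Outside an event of probability 2Bδ, we have Y_i^± = Ỹ_i^± for all i and both signs.

The trees 𝒯_{e_i} have disjoint sets of nodes, and their tubes are disjoint by Lemma 2(a). Since φ_ν is fixed, the triples (γ(i), Ỹ_i⁻, Ỹ_i⁺) are independent for different i.

By (6), γ(i) = g has probability 40s/Q = 1/50. Conditionally on this event, the expression in (6) is uniform on [−20s, 20s). Hence

$$\mathbb E[\tilde Y_i^\pm\mid\gamma(i)=g]=\Psi_{e_i}\big(o_{e_i}+j_i^\pm-\varphi_\nu-gQ/4\big).$$

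Put τ_g = j₀−φ_ν−gQ/4 modulo Q. If τ_g ∈ [s, 969s], then by (8) the independent variables

$$Z_i=\mathbf 1\{\gamma(i)=g\}\big(\tilde Y_i^--\tfrac1m-\tfrac12\big)$$

have means at least (1/50)(1/200−1/1000) = 1/12500. Their variances are at most 1. Chebyshev's inequality gives ℙ(∑Z_i ≤ 0) ≤ 12500²/B.

If instead −τ_g ∈ [s, 969s], the same argument applied to Ỹ_i⁺ + 1/m − 1/2 gives a negative sum, with the same probability bound.

Exclude all these events. By (1), their total probability is at most

$$4\cdot12500^2/B+4B\delta\le\beta$$

when q is small. By (9), every evaluation of (2) that is relevant to the cell and takes place in a box without damage now gives

$$G_g=1\ \text{ if }\tau_g\in[s,969s],\qquad G_g=0\ \text{ if }-\tau_g\in[s,969s].\tag{10}$$

**Step 5: frequency doubling.** Take τ₀ ∈ [0,Q). It is k-safe, so its distance from (Q/4)ℤ is at least s. By (10):

- If 0 < τ₀ < Q/4, then G₀ = 1 and G₁ = 0.
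- If Q/4 < τ₀ ≤ 5Q/8, then G₁ = 1.
- If 5Q/8 ≤ τ₀ < Q, then G₀ = 0.

Thus G₀∧¬G₁ equals 1 exactly when τ₀ ∈ (0, Q/4). In the same way, G₂∧¬G₃ equals 1 exactly when τ₀ ∈ (Q/2, 3Q/4). Since P_k = Q/2, the output of (2) is sq_k(j₀−φ_ν).

At an undamaged point of the cell, this output is obtained for at least n−1 indices ι at every relevant ring. By Lemma 4, the cell is correct. ∎

## 8. Proof of the theorem

Choose N, and then ε, so that Proposition 8 holds and each point is damaged with probability at most δ ≤ ρ/100. Fix any rates of the form (3). Put P = P₀. Let O be the indicator that a state has a gate label with flag 1 and has lane 1 on.

For each K, give all roots phase 0, and give all other nodes independent uniform phases. Tune all nodes of level at most K, and start the programmed system η^K at time 0.

Let j ≥ T₀ with j ≡ P/4 modulo P. Both j and j+P/2 are 0-safe, and the square wave takes the values 1 and 0 there. By Proposition 8 and Lemma 4, every site v in the column of a good root satisfies

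$$\mathbb E\,O(\eta^K_j(v))-\mathbb E\,O(\eta^K_{j+P/2}(v))\ge1-2\beta-2\delta .$$

At any other site, O = 1 requires a wrong label. So the same difference is at least −δ there.

For t ∈ {0, P/2, P}, average the law of θ_vη^K_{j+iP+t} over v ∈ [−J,J]^d and 0 ≤ i < J. Let J → ∞ along a subsequence on which the three averages converge and the density of good root columns tends to a limit of at least ρ/2. The limits μ_K^t are translation invariant, and

$$\mu_K^P=\mu_K^0,\qquad\mu_K^0(O)-\mu_K^{P/2}(O)\ge\frac\rho2(1-2\beta-2\delta)-\delta\ge\frac\rho4,\tag{11}$$

where O is evaluated at the origin.

It remains to remove the drive. Let Ξ be a local function, let t ≤ P, and let R be large. Run the programmed system and the undriven system (3) for time t, from the same configuration and with the same marks.

Suppose that no driven column is within distance R of v. Then the two values of Ξ∘θ_v agree unless a chain of rings reaches the support of Ξ∘θ_v from a driven column within time P. The probability of this is at most some ε_Ξ(R), which tends to 0 as R → ∞, uniformly in K and in the configuration.

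The driven columns have density at most ρ(B2^{−D−1})^K. Therefore, for t ∈ {0, P/2, P},

$$|\mu_K^t(\Xi)-\mu_K^0(S_t\Xi)|\le2\|\Xi\|_\infty\Big(\varepsilon_\Xi(R)+(2R+1)^{D+1}\rho\,(B2^{-D-1})^K\Big).$$

By (1), B < 2^{D+1}. Letting K → ∞ and then R → ∞ shows that the left side tends to 0.

Let μ be a subsequential weak limit of the measures μ_K^0. It is translation invariant. Since S_tΞ is continuous, μ_K^t converges to μS_t along the same subsequence. Passing to the limit in (11) gives

$$\mu S_P=\mu,\qquad\mu(O)-\mu S_{P/2}(O)\ge\rho/4 .$$

This proves the theorem with c₀ = ρ/4. ∎

**Remark.** The same limit shows that the result is a case of spontaneous symmetry breaking in the usual sense: a periodic forcing of vanishing density leaves an oscillation of fixed amplitude. Two questions remain. One is the smallest dimension in which a finite-range periodic orbit exists. The other is whether a finite-range continuous-time system can be non-ergodic while having a unique stationary measure ([9, Chapter I, Problem 4]; see [2] for discrete time).
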